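\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\def\R{\mathbb R}\def\Z{\mathbb Z}\def\mC{\mathbb C}\def\mB{\mathbb B}
\def\mE{\mathbb E}\def\mP{\mathbb P}
\def\cZ{\mathcal Z}\def\cA{\mathcal A}\def\cR{\mathcal R}\def\cP{\mathcal P}
\def\eps{\varepsilon}\def\e{\mathrm e}\def\dif{\mathrm d}\def\1{\mathbf 1}
\def\<{\langle}\def\>{\rangle}\def\wt{\widetilde}
\allowdisplaybreaks

\begin{document}

\title[Navier--Stokes equations with heavy-tailed noise]
{Ergodicity of 2D Navier--Stokes equations driven by degenerate heavy-tailed noise: necessary and sufficient conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}

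\begin{abstract}
Let $\nu>0$, and let $L$ be a L\'evy process whose small jumps are at least as frequent as those of some nondegenerate symmetric stable process. We study the vorticity equation
$$
\dif w_t=[\nu\Delta w_t+B(w_t,w_t)]\dif t+Q\dif L_t
$$
on the two-dimensional torus, where the noise may act in only four directions. We prove that an invariant probability measure exists if and only if $L_1$ has a logarithmic moment. It is then unique and attracts every solution in total variation. The convergence is exponential if and only if $L_1$ has a moment of some positive order. In particular, the equation driven by a degenerate $\alpha$-stable process is exponentially ergodic for every $\alpha\in(0,2)$ and every viscosity. The proof combines a Lyapunov function with a localized proof of the strong Feller property. Heat kernel bounds are replaced by an observability estimate, which we derive from the infinite divisibility of the noise.
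\end{abstract}

\maketitle

\section{Introduction}

Let $H$ be the space of real square integrable functions with mean zero on $\mathbb T^2=\R^2/2\pi\Z^2$. The vorticity of a randomly stirred fluid with viscosity $\nu>0$ solves
\begin{equation}\label{NS}
\dif w_t=[\nu\Delta w_t+B(w_t,w_t)]\dif t+Q\dif L_t,\qquad w_0=x\in H,
\end{equation}
where $B(w,w'):=-(\nabla^\perp\Delta^{-1}w)\cdot\nabla w'$, the map $Q:\R^d\to H$ is linear, and $L$ is a L\'evy process in $\R^d$ with L\'evy measure $\eta$. We denote the transition semigroup by $P_t$. Without the term $B$, this is an Ornstein--Uhlenbeck equation. By a theorem of Sato and Yamazato \cite{SY84}, for injective $Q$ it has an invariant probability measure exactly when
\begin{equation}\label{log}
\int_{|z|>1}\log|z|\,\eta(\dif z)<\infty.
\end{equation}
For the nonlinear equation, the case of main interest is that of a few forced modes, chosen independently of $\nu$. When $L$ is a Brownian motion, Hairer and Mattingly \cite{HM06,HM08} proved that four directions suffice for unique ergodicity and for exponential mixing in a Wasserstein distance. Bounded degenerate forces were treated in \cite{KNS20}. The closest result for jump noise is due to Peng, Zhai and Zhang \cite{PZZ24}. They proved uniqueness of the invariant measure when $L$ is a subordinated Brownian motion whose subordinator has infinite activity and an \emph{exponential} moment.

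\medskip

These results exclude heavy-tailed forces, and in particular every $\alpha$-stable process with $\alpha<2$. For stable noise, invariant measures of the 2D Navier--Stokes equations were constructed in \cite{DXZ11}. We know of no published uniqueness theorem when this noise is degenerate. The obstacle is that the methods above bring two solutions together at an exponential rate over an infinite time interval. The known stability bounds allow a jump of size $R$ to multiply their distance by $\e^{CR}$ or more, and the largest jump of an $\alpha$-stable process before time $t$ is of order $t^{1/\alpha}$. For $\alpha<1$, no exponential rate compensates for this loss.

For stable-driven SDEs in $\R^d$, Zhang and Zhang \cite{ZZ22} obtained exponential ergodicity for all $\alpha\in(0,2)$, with coefficients that may grow very fast. They prove the strong Feller property and irreducibility after stopping the process, with constants that may depend on the stopping level in any way. Large excursions then enter only through a Lyapunov function of small order. We carry this idea over to \eqref{NS}, with the following outcome.

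\begin{enumerate}
\item[(i)] Equation \eqref{NS} with degenerate $\alpha$-stable noise is exponentially ergodic in total variation for all $\alpha\in(0,2)$, including the range $\alpha\le1$ in which the force has no mean.
\item[(ii)] For noises with arbitrary large jumps, we characterize both ergodicity and exponential ergodicity. The criterion for ergodicity is again \eqref{log}.
\end{enumerate}

We work under two hypotheses.

\medskip\noindent
{\bf (H$_Q$)} The map $Q$ is injective and its range consists of trigonometric polynomials. The range contains $\cos(k\cdot\mathbf x)$ and $\sin(k\cdot\mathbf x)$ for all $k$ in a finite symmetric set $\cZ\subset\Z^2\setminus\{0\}$, which generates the group $\Z^2$ and has two elements of different lengths.

\medskip\noindent
{\bf (H$_\alpha$)} There are $\alpha\in(0,2)$, $r_0>0$ and a finite symmetric measure $\Sigma$ on $\mathbb S^{d-1}$, whose support spans $\R^d$, such that
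$$
\eta(A)\ge\int_{\mathbb S^{d-1}}\int_0^{r_0}\1_A(r\theta)\frac{\dif r}{r^{1+\alpha}}\,\Sigma(\dif\theta),\qquad A\in\mathscr B(\R^d).
$$

\begin{remark}
The condition on $\cZ$ is that of \cite{HM06}. Lower bounds like {\bf (H$_\alpha$)} are common in the study of couplings of L\'evy processes \cite{SSW12}. The measure $\eta$ itself may be singular and asymmetric, and it is subject to no upper bound. The drift and the Gaussian part of $L$ are arbitrary and may vanish. Our theorem does not contain that of \cite{PZZ24}, where the small jumps may be sparser.
\end{remark}

Put $V_p(x):=(1+\|x\|^2)^{p/2}$ for $p>0$, where $\|\cdot\|$ is the norm of $H$.

\begin{theorem}\label{Main}
Let $\nu>0$ and assume {\bf (H$_Q$)} and {\bf (H$_\alpha$)}. For each $t>0$, the map $x\mapsto P_t(x,\cdot)$ is continuous in total variation. Furthermore:

{\rm (i)} An invariant probability measure $\mu$ exists if and only if \eqref{log} holds. In that case it is unique, and
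$$
\lim_{t\to\infty}\|P_t(x,\cdot)-\mu\|_{\rm Var}=0\quad\text{for every }x\in H.
$$

{\rm (ii)} If $p>0$ and
\begin{equation}\label{pow}
\int_{|z|>1}|z|^p\,\eta(\dif z)<\infty,
\end{equation}
then there are $C,\gamma>0$ such that
$$
\sup_{|f|\le V_p}|P_tf(x)-\mu(f)|\le C\e^{-\gamma t}V_p(x),\qquad t\ge0,\ x\in H.
$$

{\rm (iii)} Conversely, suppose that $\mu$ exists and that, for some $\gamma>0$ and every $x$, we have $\sup_{t\ge0}\e^{\gamma t}\|P_t(x,\cdot)-\mu\|_{\rm Var}<\infty$. Then \eqref{pow} holds for some $p>0$.
\end{theorem}

In both examples below, $d=4$ and
$$
Qz=z_1\sin\mathbf x_1+z_2\cos\mathbf x_1+z_3\sin(\mathbf x_1+\mathbf x_2)+z_4\cos(\mathbf x_1+\mathbf x_2).
$$

\begin{example}
Let $\alpha\in(0,2)$. Let $L$ be a rotationally invariant $\alpha$-stable process, or let its components be independent symmetric $\alpha$-stable processes. Then (ii) applies for every $p\in(0,\alpha)$ and every $\nu>0$.
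\end{example}

\begin{example}
Let $\eta$ have density $|z|^{-4-\alpha}$ for $|z|\le2$ and $|z|^{-4}(\log|z|)^{-1-\beta}$ for $|z|>2$, where $\beta>0$. If $\beta\le1$, the fluid has no stationary state. If $\beta>1$, it has exactly one, and the convergence to it holds in total variation but is not exponential.
\end{example}

The local input in \cite{ZZ22} consists of heat kernel estimates, which have no counterpart in $H$. The classical proofs of the strong Feller property for SPDEs, such as \cite{FM95,PSXZ12}, use noise in infinitely many directions. Our substitute is a quantitative form of the nondegeneracy of the Malliavin matrix on cones, a property established in \cite{MP06,HM06,PZZ24}. We show that, for the adjoint linearized equation, wave numbers up to $N$ can be observed from the forced modes at a cost $\exp(N^{13/8})$. The viscosity damps the other modes at the rate $\nu N^2$, and $13/8<2$. As in the method of Lebeau and Robbiano \cite{LR95}, infinitely many corrections of the noise then fit into a finite time interval, on which we can localize.

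The difficulty is that wave number $N$ is reached only through a Lie bracket of length about $N$, whose contribution may be hidden by exponentially many other terms. We isolate it by an extrapolation of Richardson type. This rests on the fact that the path of $L$ on $[0,k\eps]$ is, after rescaling time, a sum of $k$ independent copies of its path on $[0,\eps]$. The necessity statements require a separate argument, since the nonlinearity might dissipate a large jump quickly by sending it to small scales. We exclude this by a stochastic version of the monotonicity of Dirichlet quotients \cite{CFKM97}.

Several other tools are borrowed. The regularized inverse of the Malliavin matrix comes from \cite{HM06}. Turning a control into a transformation of the noise follows \cite{Sh15,KNS20}. Adding a jump to a L\'evy path is a known device, see for example \cite{W11}. For Gaussian noise, the relation between observability and smoothing has recently been studied in \cite{LX26a,LX26b}, and a quantitative observability estimate for the primitive equations appears in \cite{LLL26}.

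Section 2 collects the tools, and Section 3 contains the observability estimate. Theorem \ref{Main} is proved in Section 4. Two deterministic lemmas are proved in the Appendix.

\section{Preliminaries}

We begin with Markov chains. Let $P$ be a Markov kernel on a Polish space, and let $\mathsf T_A\ge1$ be the first return time to a set $A$. Suppose that there is a probability measure $\varphi$ such that, whenever $\varphi(A)>0$, each point $x$ satisfies $P^n(x,A)>0$ for all large $n$. Then $P$ is irreducible and aperiodic, and the space is a countable union of small sets \cite[Proposition 5.2.4]{MT09}. Hence a Borel set $D$ is small as soon as
\begin{equation}\label{small}
\varphi(A)>0\ \Longrightarrow\ \inf_{x\in D}P^n(x,A)>0\ \text{ for some }n.
\end{equation}
The next statement is contained in \cite[Theorems 14.0.1, 15.0.1 and 15.2.6]{MT09}.

\begin{theorem}\label{MT}
Let $P$ be irreducible and aperiodic, let $D$ be small, and let $V\ge0$ be finite and measurable.

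{\rm (a)} If $PV\le V-c+C\1_D$ with $c>0$, then $P$ has a unique invariant probability measure $\mu$, and $\|P^n(x,\cdot)-\mu\|_{\rm Var}\to0$ for all $x$.

{\rm (b)} If $V\ge1$ and $PV\le(1-c)V+C\1_D$ with $c>0$, then for some $C',\gamma>0$ we have $\sup_{|f|\le V}|P^nf-\mu(f)|\le C'\e^{-\gamma n}V$.

{\rm (c)} Suppose that $\mu$ is an invariant probability measure and that, for some $\gamma>0$ and all $x$, $\sup_n\e^{\gamma n}\|P^n(x,\cdot)-\mu\|_{\rm Var}<\infty$. If $\mu(A)>0$, then for $\mu$-almost every starting point, $\mathsf T_A$ has a finite exponential moment.
\end{theorem}

We also recall Kac's inequality, valid for any invariant probability measure:
\begin{equation}\label{Kac}
\int_A\mE_x\mathsf T_A\,\mu(\dif x)\le1.
\end{equation}
From \cite{BG73} we need the following Remez inequality. If $\cP$ is a polynomial of degree at most $D$, the set $\mathcal K\subset\R^n$ is a convex body and $E\subset\mathcal K$ has positive measure, then
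\begin{equation}\label{Remez}
\sup_{\mathcal K}|\cP|\le\big(4n|\mathcal K|/|E|\big)^D\sup_E|\cP|.
\end{equation}
The complex case reduces to the real one by taking the real part of a unimodular multiple of $\cP$.

\medskip

We normalize the measure on $\mathbb T^2$, put $e_k:=\e^{{\rm i}k\cdot\mathbf x}$, and write $w=\sum_kw_ke_k$. The product $\<\cdot,\cdot\>$ of $H$ and the map $B$ are extended \emph{bilinearly} to complex functions, and a star denotes the transpose. Let $\Pi_N$ be the projection onto the space $H_N$ of modes $|k|\le N$, and let $\mB_R$ be the closed ball of radius $R$ in $H$. Set
$$
\|w\|_\rho^2:=\sum_k\e^{2\rho|k|}|w_k|^2,\qquad \wt B(w,w'):=B(w,w')+B(w',w).
$$
For a c\`adl\`ag path $\ell$ with $\ell_0=0$, let $w_t=\Phi_t(x,\ell)$ solve \eqref{NS} with $\ell$ in place of $L$. Paths carry the supremum norm $\|\cdot\|_\infty$ on the time interval under consideration. Let $J_{s,t}$ be the propagator of $\dot f=\nu\Delta f+\wt B(w_t,f)$. Thus
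\begin{equation}\label{der}
D_x\Phi_t=J_{0,t},\qquad D_\ell\Phi_t\,[z\1_{[s,\infty)}]=J_{s,t}Qz,\quad 0<s\le t.
\end{equation}
The next two lemmas are proved in the Appendix. The first is standard, and its part (iii) goes back to \cite{FT89}.

\begin{lemma}\label{flow}
{\rm (i)} For all $\rho\ge0$, $\|(-\Delta)^{-3/4}B(w,w')\|_\rho\le C\|w\|_\rho\|w'\|_\rho$.

{\rm (ii)} The map $\Phi_t$ is smooth. It is bounded on bounded sets, together with its first two derivatives, locally uniformly in $t\ge0$. Also $\|\Phi_t(x,0)\|\le\e^{-\nu t}\|x\|$.

{\rm (iii)} For $R,t>0$ there are $\rho,M>0$ such that $\|\Phi_s(x,\ell)\|_\rho\le M$ whenever $s\in[t/2,t]$ and $\|x\|,\|\ell\|_\infty\le R$.

{\rm (iv)} For $\rho,M>0$ there are $t_*,M'>0$ such that, if $\|x\|_\rho\le M$, $\|\ell\|_\infty\le2$ and $0\le s\le t\le t_*$, then
$$
\|w_t\|_\rho\le M',\qquad\|J_{s,t}f\|\le2\|f\|,\qquad\|J_{s,t}f\|_\rho\le2\|f\|_\rho.
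$$
\end{lemma}

The second lemma adds a bound on the number of steps to the lattice analysis of \cite{HM06}. We write $B_j:=\wt B(e_j,\cdot)$.

\begin{lemma}\label{lattice}
There are $c,C>0$ such that, for each nonzero $k\in\Z^2\setminus\cZ$, one can find $1\le m\le C|k|$ and $j_0,\dots,j_m\in\cZ$ with
$$
B_{j_1}\cdots B_{j_m}e_{j_0}=b_ke_k,\qquad|b_k|\ge c^m.
$$
\end{lemma}

We turn to the noise. Removing the jumps larger than one and applying Doob's inequality gives
\begin{equation}\label{sup}
\mP\Big(\sup_{s\le t}|L_s|>\delta\Big)\le Ct/\delta^2,\qquad t,\delta\in(0,1].
\end{equation}

\begin{lemma}\label{add}
Let $\pi$ be a probability measure on $(0,\infty)\times\R^d$ with $\lambda\pi\le\dif t\otimes\eta$ for some $\lambda>0$. Let $(t,z)$ have law $\pi$ and be independent of $L$. Then the law of $L+z\1_{[t,\infty)}$ is absolutely continuous with respect to that of $L$, and their distance in total variation is at most $\lambda^{-1/2}$.
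\end{lemma}

\begin{proof}
By thinning, $L$ is the sum of $\mathsf N$ independent jumps with law $\pi$ and an independent process, where $\mathsf N$ is Poisson with mean $\lambda$. The extra jump replaces $\mathsf N$ by $\mathsf N+1$. The law of $\mathsf N+1$ has density $n/\lambda$ with respect to that of $\mathsf N$, and $\mE|\mathsf N/\lambda-1|\le\lambda^{-1/2}$.
\end{proof}

Fix a basis $\theta_1^0,\dots,\theta_d^0$ of $\R^d$ in the support of $\Sigma$. Choose neighbourhoods $U_a\subset\mathbb S^{d-1}$ of $\theta_a^0$ so small that the matrices $(\theta_1,\dots,\theta_d)$, $\theta_a\in U_a$, have uniformly bounded inverses. A \emph{packet} of size $\sigma\le r_0/2$ on an interval $I$ is the random path
$$
\sigma\sum_{a=1}^d\xi_a\theta_a\1_{[t_a,\infty)}.
$$
Here the \emph{times} $t_a$ are uniform on $I$, the \emph{directions} $\theta_a$ are distributed according to $\Sigma$ conditioned on $U_a$, the \emph{amplitudes} $\xi_a$ are uniform on $[1,2]$, and all these variables are independent. By {\bf (H$_\alpha$)}, Lemma \ref{add} applies to each of the $d$ jumps with $\lambda=c|I|\sigma^{-\alpha}$. Consequently, if $Y$ is a sum of $m$ packets of size $\sigma$ on intervals of length at least $l$, independent of each other and of $L$, then
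\begin{equation}\label{packet}
\|{\rm Law}(L+Y)-{\rm Law}(L)\|_{\rm Var}\le Cm\,l^{-1/2}\sigma^{\alpha/2}.
\end{equation}
For fixed times and directions, we write $Y=Y^\xi$ as a linear function of the vector $\xi$ of all amplitudes.

\section{An observability estimate}

In this section and in Lemma \ref{step}, constants may depend on $\nu$, $Q$, the law of $L$, and two given numbers $\rho,M>0$. The integer $N$ is assumed large in terms of the same data. Put
$$
K:=N^2,\quad T:=N^{-5},\quad\Lambda:=N^{13/8},\quad q:=\lceil\sqrt N\rceil,\quad\eps:=\exp(-\sqrt N\log^2N).
$$
On $H_K$ define $F(u):=\nu\Delta u+\Pi_KB(u,u)$ and $A(u):=DF(u)$. By Lemma \ref{flow}(i),
\begin{equation}\label{FA}
\|F(u)\|+\|A(u)\|\le CN^4(1+\|u\|)^2,
\end{equation}
also for complex $u$. The Galerkin system and its adjoint linearization,
\begin{equation}\label{Gal}
\dif u_t=F(u_t)\dif t+Q\dif L_t,\qquad\dot p_t=-A(u_t)^*p_t,\qquad(u_0,p_0)=(x,\psi),
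\end{equation}
define a Markov process in $H_K\times H_K$. It does not explode, by the energy estimate in the Appendix. The following lemma is the main step of the paper.

\begin{lemma}\label{trial}
Suppose that $x,\psi\in H_K$ satisfy
\begin{equation}\label{hyp}
\|x\|\le M,\qquad\|\psi\|\le2,\qquad\|\Pi_N\psi\|\ge\tfrac18.
\end{equation}
Then
$$
\mP\Big(\sup_{t\le q\eps}|Q^*p_t|\ge\e^{-\Lambda/2}\Big)\ge2^{-q-3}.
$$
\end{lemma}

\begin{proof}
Choose $k$ with $|k|\le N$ and $|\<\psi,e_k\>|\ge c/N$. For $j\in\cZ$ we have $|\<p,e_j\>|\le C|Q^*p|$. Hence, if $k\in\cZ$, the required bound holds at $t=0$. Otherwise, take $m\le CN$ and $j_0,\dots,j_m$ from Lemma \ref{lattice}.

\smallskip
(i) \emph{Perturbations of the path.} Let $\sigma:=\eps^{2/\alpha}\le\eps$. Divide $[0,1]$ into consecutive intervals $I_1,\dots,I_m$ of length $1/m$. Place one packet of size $\sigma$ on the initial part and one on the final part of each $I_i$, both parts having length $\kappa/m$. Let $Y^\xi$, $\xi\in[1,2]^{2dm}$, be the sum of these packets.

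Let $h$ be a complex linear combination of the $2d$ functions $\theta_a\1_{[t_a,\infty)}$ belonging to $I_i$, with coefficient vectors $b,b'\in\mC^d$ for the two packets. If $\Theta,\Theta'$ are the corresponding matrices of directions, then
$$
\Big(h(1),\ m\int_{I_i}h\,\dif t\Big)=(\Theta b+\Theta'b',\ \Theta b)+O\big(\kappa(|b|+|b'|)\big).
$$
We fix a small constant $\kappa$ for which this linear map has a uniformly bounded inverse. We then obtain such combinations $h_i$, with coefficients bounded by $C$, that satisfy
\begin{equation}\label{hi}
h_i=0\ \text{ outside }I_i,\qquad\int_{I_i}Qh_i\,\dif t=e_{j_i}/m.
\end{equation}
They depend on the times and directions, but not on $\xi$.

\smallskip
(ii) \emph{A mixed derivative.} Let $s\in\mC$, let $y:[0,1]\to\mC^d$ be bounded and measurable, and let $h:=\sum_i\zeta_ih_i$ with $\zeta\in\mC^m$. Writing $u=v+Qy$, consider on $[0,1]$ the system
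\begin{equation}\label{aux}
\dot v=sF(u)+A(u)Qh,\qquad\dot p=-\big[sA(u)+\Pi_K\wt B(Qh,\cdot)\big]^*p,
\end{equation}
with initial value $(x,\psi)$. Set $\wt G(s,y,\zeta):=\<p(1),e_{j_0}\>$. In the region $|s|,|\zeta_i|\le N^{-5}$, $\|y\|_\infty\le1$, the right-hand sides and their Lipschitz constants are $O(1/N)$ on bounded sets. By Picard iteration, $\wt G$ is holomorphic there and $|\wt G|\le3$. Define
$$
G(s,y):=\wt G(s,y,0),\qquad g(s,y):=\partial_{\zeta_1}\cdots\partial_{\zeta_m}\wt G(s,y,0).
$$
Cauchy's estimate gives $|g|\le3N^{5m}$. For real $s\in(0,N^{-5}]$, a change of time shows that the solution of \eqref{Gal} satisfies
\begin{equation}\label{resc}
\<p_s,e_{j_0}\>=G\big(s,(L_{st})_{t\le1}\big)\quad\text{if }\sup_{t\le s}|L_t|\le1.
\end{equation}

Since $F$ is quadratic, the system that defines $G(s,y+h)$ is \eqref{aux} with $s\zeta$ in place of $\zeta$ and one more term in the equation for $v$. The $h_i$ have disjoint supports, so this term is
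$$
s\Pi_KB(Qh,Qh)=s\sum_i\zeta_i^2\,\Pi_KB(Qh_i,Qh_i).
$$
It changes only those monomials in the Taylor series in $\zeta$ that are divisible by some $\zeta_i^2$. Therefore, for $\|y\|_\infty<1$,
\begin{equation}\label{mixed}
\partial_{\zeta_1}\cdots\partial_{\zeta_m}\Big|_{\zeta=0}G\Big(s,y+\sum_i\zeta_ih_i\Big)=s^mg(s,y).
\end{equation}
When $s=0$, by \eqref{hi}, the propagator of the equation for $p$ across $I_i$ equals ${\rm Id}-\zeta_i(\Pi_KB_{j_i})^*/m+O(\zeta_i^2)$. All wave numbers generated in the product $B_{j_1}\cdots B_{j_m}e_{j_0}$ are $O(N)$, so $\Pi_K$ has no effect on them. Thus
\begin{equation}\label{g0}
|g(0,0)|=m^{-m}|\<\psi,B_{j_1}\cdots B_{j_m}e_{j_0}\>|\ge\e^{-CN\log N}.
\end{equation}

\smallskip
(iii) \emph{Extrapolation.} Let $L^1,\dots,L^q$ be independent copies of $(L_{\eps t})_{t\le1}$, independent of the packets. By \eqref{sup}, with probability at least $1/2$ we have $\|L^i\|_\infty\le\eps^{1/4}$ for all $i$. On this event the function
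$$
f(\lambda):=g\Big(\eps\sum_i\lambda_i,\ \sum_i\lambda_iL^i\Big)
$$
is holomorphic for $|\lambda_i|\le1+\eps^{-1/5}$. Since $\eps^q\le\e^{-N\log^2N}$, Cauchy's estimate and \eqref{g0} yield
$$
\Big|\sum_{S\subset\{1,\dots,q\}}(-1)^{|S|}f(\1_S)\Big|
=\Big|\int_{[0,1]^q}\partial_1\cdots\partial_qf\,\dif\lambda\Big|
\le3N^{5m}\eps^{q/5}\le\tfrac12|f(0)|.
$$
So $|f(\1_S)|\ge2^{-q-1}|f(0)|$ for some nonempty $S$. There are fewer than $2^q$ such sets. Hence there is a \emph{deterministic} nonempty $S$ such that, with $s:=|S|\eps$ and $L^S:=\sum_{i\in S}L^i$, the event
$$
E:=\big\{\|L^S\|_\infty\le\tfrac12,\ \ |g(s,L^S)|\ge2^{-q-1}|g(0,0)|\big\}
$$
has probability at least $2^{-q-1}$. Note that $L^S$ has the same law as $(L_{st})_{t\le1}$.

\smallskip
(iv) \emph{From the derivative to the function.} Condition on $L^S$ and on the times and directions, and suppose that $E$ occurs. The function $\chi(\xi):=G(s,L^S+Y^\xi)$ is holomorphic and bounded by $3$ on the polydisc $|\xi_a|\le(4dm\sigma)^{-1}$. Each $\sigma h_i$ equals $Y^{b_i}$, where the vectors $b_i$ have disjoint supports and bounded entries. By \eqref{mixed}, the derivative of $\chi$ at $0$ in the directions $b_1,\dots,b_m$ is $(\sigma s)^mg(s,L^S)$.

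Cauchy's estimate and \eqref{g0} now give an integer constant $C_1\ge m/N$ such that each Taylor polynomial of $\chi$ at $0$ of degree at least $m$ has supremum at least $\sigma^{C_1N}$ on the unit polydisc. Let $\cP$ be the Taylor polynomial of degree $D:=4C_1N$. On the cube $\mathcal K:=[1,2]^{2dm}$,
$$
|\chi-\cP|\le3\sum_{i>D}(8dm\sigma)^i\le\sigma^{2C_1N}.
$$
Expand $\cP$ in products of Chebyshev polynomials in the variables $2\xi_a-3$. There are at most $2^{2dm+D}$ products, each is bounded by $11^D$ on the unit polydisc, and each coefficient is at most $2^D\sup_{\mathcal K}|\cP|$ in modulus. Therefore $\sup_{\mathcal K}|\cP|\ge C^{-N}\sigma^{C_1N}$. By \eqref{Remez}, on at least half of $\mathcal K$ we have
$$
|\chi|\ge N^{-CN}\sigma^{C_1N}-\sigma^{2C_1N}\ge\sigma^{2C_1N}.
$$
It follows that
$$
\mP\big(\|L^S+Y\|_\infty\le1,\ |G(s,L^S+Y)|\ge\sigma^{2C_1N}\big)\ge2^{-q-2}.
$$
In the original time scale, the packets lie on intervals of length at least $\kappa\eps/m$. By \eqref{packet}, removing $Y$ changes this probability by at most $CN^{3/2}\eps^{1/2}\le2^{-q-3}$. The lemma follows from \eqref{resc}, because $s\le q\eps$ and $\log\sigma^{-2C_1N}=O(N^{3/2}\log^2N)=o(\Lambda)$.
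\end{proof}

The probability in Lemma \ref{trial} is small, but the time needed is far smaller. Repetition therefore gives a bound that is uniform in the adjoint vector.

\begin{lemma}\label{cone}
Let $\|x\|_\rho\le M$. Outside an event of probability at most $\e^{-N}$, the bound $\sup_{t\le T}|L_t|\le2$ implies
$$
\sup_{t\le T}|Q^*J_{t,T}^*\phi|\ge\e^{-\Lambda}\|\phi\|\quad\text{for all }\phi\in H\text{ with }\|\Pi_N\phi\|\ge\tfrac14\|\phi\|.
$$
\end{lemma}

\begin{proof}
Let $E:=\{\sup_{t\le T}|L_t|\le2\}$. Solve \eqref{Gal} with $u_0=\Pi_Kx$, and let $\bar J_{s,t}$ be the propagator of $\dot f=A(u_t)f$. By \eqref{FA}, on $E$,
\begin{equation}\label{near}
\|u_t\|\le M+2\|Q\|+1,\qquad\|\bar J_{s,t}^{\,\pm1}-{\rm Id}\|\le C/N,\qquad s\le t\le T.
\end{equation}
Since $\dim H_K\le CN^4$, the set $\Gamma:=\{\psi\in H_K:\|\psi\|\le\frac32,\ \|\Pi_N\psi\|\ge\frac15\}$ contains an $\e^{-\Lambda}$-net with at most $\exp(CN^4\Lambda)\le\exp(N^6)$ points.

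Fix $\psi$ in this net. On $E$, the pair $(u_t,p_t)$ satisfies \eqref{hyp} for all $t\le T$, with $M$ enlarged as in \eqref{near}. Apply Lemma \ref{trial} and the Markov property at the multiples of $q\eps$. This gives
$$
\mP\Big(E,\ \sup_{t\le T}|Q^*p_t|<\e^{-\Lambda/2}\Big)\le(1-2^{-q-3})^{\lfloor T/(q\eps)\rfloor}\le\exp(-N^7).
$$
Take a union bound over the net and use the linearity of $p$ in $\psi$. Outside an event of probability at most $\e^{-N}$, we obtain on $E$ that $\sup_{t\le T}|Q^*p_t|\ge\frac12\e^{-\Lambda/2}$ for \emph{all} $\psi\in\Gamma$. If $\phi$ is a unit vector as in the statement, then $\psi:=\bar J_{0,T}^*\Pi_K\phi$ belongs to $\Gamma$, and $p_t=\bar J_{t,T}^*\Pi_K\phi$. Hence
\begin{equation}\label{galobs}
\sup_{t\le T}|Q^*\bar J_{t,T}^*\Pi_K\phi|\ge\tfrac12\e^{-\Lambda/2}.
\end{equation}

It remains to remove the truncation on $E$. By Lemma \ref{flow}(iv), $\|w_t-\Pi_Kw_t\|\le C\e^{-\rho K}$. By Lemma \ref{flow}(i), $\Pi_Kw$ therefore solves the equation for $u$ up to an error $O(N^3\e^{-\rho K})$. As $N^4T\le1$, Gronwall's lemma gives $\|w_t-u_t\|\le C\e^{-\rho K}$. For $|z|\le1$, the function $f_s:=J_{t,s}Qz$ satisfies $\|f_s\|_\rho\le C$. In the same way, $\Pi_Kf$ solves $\dot f=A(u_s)f$ up to an error $O(N^3\e^{-\rho K})$. Thus
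$$
\|J_{t,T}Q-\bar J_{t,T}Q\|\le C\e^{-\rho N^2},
$$
which is negligible in \eqref{galobs}.
\end{proof}

From now on we take $N=n^8$, so that $\Lambda=n^{13}$, and we put $\tau=\tau_n:=n^{-2}$.

\begin{theorem}\label{obs}
Let $\|x\|_\rho\le M$. With probability at least $1-C\tau$,
\begin{equation}\label{obsineq}
\|J_{0,\tau}^*\phi\|\le2\e^{\Lambda}\sup_{t\le\tau}|Q^*J_{t,\tau}^*\phi|+\e^{-\Lambda}\|\phi\|\quad\text{for all }\phi\in H.
\end{equation}
\end{theorem}

\begin{proof}
By \eqref{sup} we may restrict ourselves to the event $\sup_{t\le\tau}|L_t|\le1$, on which $\|w_t\|_\rho\le M'$. Apply Lemma \ref{cone} with $M'$, and the Markov property, on each interval $[s-T,s]$, $s\in\{T,2T,\dots,\tau\}$. The exceptional events have total probability at most $n^{38}\e^{-N}\le\tau$, and we discard them.

Put $\phi_t:=J_{t,\tau}^*\phi$. If $\|\Pi_N\phi_s\|\ge\frac14\|\phi_s\|$ at one of these times $s$, then
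$$
\|\phi_0\|\le2\|\phi_s\|\le2\e^\Lambda\sup_{t\le\tau}|Q^*\phi_t|.
$$
Suppose instead that the opposite inequality holds at all of them. We have $-\dot\phi_t=\nu\Delta\phi_t+\wt B(w_t,\cdot)^*\phi_t$, where
$$
\|\wt B(w_t,f)\|\le C\|\nabla f\|,\qquad|\<\wt B(w_t,f),f\>|=|\<B(f,w_t),f\>|\le C\|f\|^2.
$$
The first bound implies
\begin{equation}\label{lip}
\|\Pi_N\dot\phi_t\|\le CN^2\|\phi_t\|,\qquad|Q^*\dot\phi_t|\le C\|\phi_t\|.
\end{equation}
Hence $\|\Pi_N\phi_t\|\le\frac13\|\phi_s\|$ on $[s-T,s]$. On this interval the second bound gives
$$
-\frac{\dif}{\dif t}\|\phi_t\|^2\le-2\nu\|\nabla\phi_t\|^2+C\|\phi_t\|^2\le-\nu N^2\big(\|\phi_t\|^2-\tfrac29\|\phi_s\|^2\big).
$$
Consequently
$$
\|\phi_{s-T}\|^2\le\big(\tfrac29+\tfrac79\e^{-\nu N^2T}\big)\|\phi_s\|^2\le\e^{-\nu N^2T/2}\|\phi_s\|^2.
$$
Since $N^2\tau=n^{14}$, iteration yields $\|\phi_0\|\le\e^{-\nu n^{14}/4}\|\phi\|\le\e^{-\Lambda}\|\phi\|$.
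\end{proof}

\section{Proof of Theorem \ref{Main}}

As in \cite{ZZ22}, we establish a Lyapunov estimate, the strong Feller property and irreducibility, in this order. A lower bound for return times then gives the converse statements. Put $V_0:=\log V_1$.

\begin{lemma}\label{lyap}
Under \eqref{log}, there are $R_0,C_0>0$ such that
$$
P_1V_0(x)\le V_0(x)-\frac\nu2+C_0\int_0^1P_s(x,\mB_{R_0})\,\dif s.
$$
Under \eqref{pow}, we have $P_tV_p\le\e^{-\nu pt/2}V_p+C$ for all $t\ge0$.
\end{lemma}

\begin{proof}
Since $\<B(w,w),w\>=0$ and $\|\nabla w\|\ge\|w\|$, It\^o's formula shows that the drifts of $V_0(w_t)$ and $V_p(w_t)$ are bounded above by
$$
-\nu(1-V_1^{-2})+\mathcal GV_0\quad\text{and}\quad-\nu p(1-V_1^{-2})V_p+\mathcal GV_p,
$$
where $\mathcal G$ is the generator of $QL$. The function $V_1$ is $1$-Lipschitz and $\|D^2V_1\|\le1/V_1$. Taylor's formula for the small jumps therefore gives
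\begin{align*}
\mathcal GV_0&\le\frac C{V_1}+\int_{|z|>1}\log\Big(1+\frac{\|Qz\|}{V_1}\Big)\eta(\dif z),\\
\frac{\mathcal GV_p}{V_p}&\le\frac C{V_1}+\int_{|z|>1}\Big[\Big(1+\frac{\|Qz\|}{V_1}\Big)^p-1\Big]\eta(\dif z).
\end{align*}
Under \eqref{log} and \eqref{pow} respectively, the right-hand sides are bounded and tend to zero as $V_1\to\infty$. So the two drifts are at most $-\nu/2+C_0\1_{\mB_{R_0}}$ and $-\nu pV_p/2+C$. Stopping the local martingales and using Fatou's lemma proves both claims.
\end{proof}

For continuous $f:H\to[0,1]$ define
$$
O_\delta f(x):=\sup_{\|y-x\|\le\delta}|f(y)-f(x)|.
$$
This function is lower semicontinuous and takes values in $[0,1]$. Let $\delta_n:=\exp(-200n^{13}/\alpha)$.

\begin{lemma}\label{step}
For $\rho,M>0$ there is $C>0$ such that, for all large $n$, all continuous $f:H\to[0,1]$ and all $x$ with $\|x\|_\rho\le M$,
$$
O_{\delta_n}(P_{\tau_n}f)(x)\le P_{\tau_n}(O_{\delta_{n+1}}f)(x)+C\tau_n.
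$$
\end{lemma}

\begin{proof}
Fix $y$ with $\|y-x\|\le\delta_n$, and put
$$
m:=\lceil\e^{2\Lambda}\rceil,\qquad\sigma:=m^{-6/\alpha},\qquad\beta:=(\sigma/m)^2.
$$
For large $n$ we have $\delta_n\le\beta^5$. Divide $[0,\tau]$ into $m$ equal intervals, and place a packet of size $\sigma$ on each. Let $Y^\xi$, $\xi\in\mathcal K:=[1,2]^{dm}$, be their sum. By \eqref{packet}, replacing $L$ by $L+Y^\xi$ changes probabilities by at most $\tau$. In particular, \eqref{obsineq} holds for the path $L+Y^\xi$ with probability at least $1-C\tau$.

Condition on $L$ and on the times and directions. Assume that the event $E:=\{\sup_{t\le\tau}|L_t|\le\frac12\}$ occurs; its complement has probability at most $C\tau$. Set
$$
W(x,\xi):=\Phi_\tau(x,L+Y^\xi),\qquad J:=D_xW(x,\xi),\qquad\cA:=D_\xi W(x,\xi).
$$
We have $\|Y^\xi\|_\infty\le|\xi|$ for all $\xi$, and $\|Y^\xi\|_\infty\le\frac12$ on $[0,3]^{dm}$. By Lemma \ref{flow}(ii), the first two derivatives of $W$ are bounded by $C$ on $\mB_{M+1}\times[0,3]^{dm}$.

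By \eqref{der}, the coordinates of $\cA^*\phi$ are $\sigma\,\theta_a\cdot Q^*J_{t_a,\tau}^*\phi$. The directions in each packet form a basis with bounded inverse, so \eqref{lip} gives
$$
\sup_{t\le\tau}|Q^*J_{t,\tau}^*\phi|\le C\sigma^{-1}|\cA^*\phi|+C\|\phi\|/m.
$$
Whenever \eqref{obsineq} holds for $L+Y^\xi$, we deduce that
$$
\|J^*\phi\|^2\le C\e^{-2\Lambda}\beta^{-1}\<(\cA\cA^*+\beta)\phi,\phi\>.
$$
With $\cR:=(\cA\cA^*+\beta)^{-1}$, this means $\|\cR^{1/2}J\|\le C\e^{-\Lambda}\beta^{-1/2}$, and hence
\begin{equation}\label{res}
\|\beta\cR J\|\le C\e^{-\Lambda}.
\end{equation}

For \emph{every} $\xi\in\mathcal K$ define $h(\xi):=-\cA^*\cR J(y-x)$. Since $\|\cR\|\le\beta^{-1}$,
\begin{equation}\label{hsmall}
|h|+\|Dh\|\le C\beta^{-2}\delta_n\le\beta\quad\text{on }\mathcal K.
\end{equation}
Moreover, $J(y-x)+\cA h=\beta\cR J(y-x)$. If \eqref{res} holds at $\xi$, Taylor's formula yields
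\begin{equation}\label{contr}
\|W(y,\xi+h(\xi))-W(x,\xi)\|\le C\e^{-\Lambda}\delta_n+C\beta^{-4}\delta_n^2\le C\e^{-n^{13}}\delta_n\le\delta_{n+1}.
\end{equation}
The last step uses $\log(\delta_n/\delta_{n+1})=O(n^{12})$.

By \eqref{hsmall}, the map $\xi\mapsto\xi+h(\xi)$ is injective on the convex set $\mathcal K$. Its Jacobian is at least $(1-\beta)^{dm}$, and its image lies in $[1-\beta,2+\beta]^{dm}$. A change of variables gives
$$
\int_{\mathcal K}f\big(W(y,\xi+h(\xi))\big)\dif\xi\le\int_{\mathcal K}f(W(y,\xi))\dif\xi+Cm\beta,
$$
and $m\beta\le\tau$. Taking expectations and using \eqref{contr}, we obtain
\begin{align*}
P_\tau f(x)&\le\mE\big[\1_Ef(W(x,\xi))\big]+C\tau\\
&\le\mE\big[\1_Ef(W(y,\xi+h(\xi)))\big]+\mE\big[O_{\delta_{n+1}}f(W(x,\xi))\big]+C\tau\\
&\le P_\tau f(y)+P_\tau(O_{\delta_{n+1}}f)(x)+C\tau.
\end{align*}
The same inequality for $1-f$ gives the bound in the other direction.
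\end{proof}

\begin{lemma}[\bf Strong Feller property]\label{SF}
For $t>0$, the map $x\mapsto P_t(x,\cdot)$ is uniformly continuous in total variation on bounded subsets of $H$.
\end{lemma}

\begin{proof}
Fix $\kappa>0$ and a bounded set. Choose $R$ so large that $\mB_R$ contains this set and $\mP(\sup_{s\le t}|L_s|>R)\le\kappa$. Take $\rho,M$ from Lemma \ref{flow}(iii), and $C$ from Lemma \ref{step}. Choose $n_0$ so that Lemma \ref{step} applies for $n\ge n_0$ and
$$
\sum_{n\ge n_0}\tau_n\le\min(t/2,\ \kappa/C).
$$
Define $t_{n_0}:=t/2$, $t_{n+1}:=t_n+\tau_n$ and $\Omega_n:=\{\sup_{s\le t_n}|L_s|\le R\}$.

Let $x\in\mB_R$, let $f:H\to[0,1]$ be Lipschitz, and set
$$
a_n:=\mE\big[\1_{\Omega_n}\,O_{\delta_n}(P_{t-t_n}f)(\Phi_{t_n}(x,L))\big].
$$
On $\Omega_n$ we have $\|\Phi_{t_n}(x,L)\|_\rho\le M$. By Lemma \ref{step} and the Markov property,
$$
a_n\le a_{n+1}+\mP(\Omega_n\setminus\Omega_{n+1})+C\tau_n.
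$$
By Lemma \ref{flow}(ii), the functions $P_sf$, $s\le t$, are uniformly equicontinuous on bounded sets. Hence $a_n\to0$, and summation gives $\mP(\Omega_{n_0}^c)+a_{n_0}\le2\kappa$.

On $\Omega_{n_0}$, the map $\Phi_{t/2}(\cdot,L)$ is Lipschitz on $\mB_R$ with a deterministic constant $C_R$. If $y\in\mB_R$ and $\|y-x\|\le\delta_{n_0}/C_R$, then
$$
|P_tf(x)-P_tf(y)|\le\mP(\Omega_{n_0}^c)+a_{n_0}\le2\kappa.
$$
Neither $n_0$ nor $C_R$ depends on $f$. The supremum over $f$ gives $\|P_t(x,\cdot)-P_t(y,\cdot)\|_{\rm Var}\le4\kappa$.
\end{proof}

\begin{lemma}[\bf Irreducibility]\label{irr}
If $P_1(0,A)>0$ and $R>0$, then for all large $n$,
$$
\inf_{x\in\mB_R}\ \inf_{t\in[n-1,n]}P_t(x,A)>0.
$$
\end{lemma}

\begin{proof}
By Lemma \ref{SF}, $P_1(\cdot,A)$ has a positive lower bound on some ball $\mB_\delta$. Let $R\e^{-\nu(n-2)}\le\delta/2$. By Lemma \ref{flow}(ii), $\Phi_s(\mB_R,L)\subset\mB_\delta$ for all $s\in[n-2,n-1]$ if $L$ is small enough on $[0,n]$. It thus suffices to show that $\mP(\|L\|_\infty\le C\kappa)>0$ for all small $\kappa$, where the norm is taken on $[0,n]$ and $C$ does not depend on $\kappa$.

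With positive probability, $L$ has no jump larger than $\kappa$ on $[0,n]$. Any such path is within $3\kappa$ of a polygonal path with rational vertices that starts at $0$. So $\mP(\|L-\ell\|_\infty\le3\kappa)>0$ for one fixed polygonal path $\ell$. Divide $[0,n]$ into intervals on which $\ell$ oscillates by at most $\kappa$. Write the increment of $-\ell$ over each interval as $\sum_ab_a\theta_a^0$, where $|b_a|\le C\kappa$. Since $\Sigma$ is symmetric, each nonzero $b_a\theta_a^0$ lies in the support of $\eta$. For each of them, add an independent jump at a uniform time of the interval, with size distributed as $\eta$ conditioned on a small ball around $b_a\theta_a^0$.

If these balls are small enough, the sum $Y$ of the added jumps satisfies $\|Y+\ell\|_\infty\le C\kappa$. Thus $\mP(\|L+Y\|_\infty\le C\kappa)>0$. By Lemma \ref{add}, the law of $L+Y$ is absolutely continuous with respect to that of $L$, and the claim follows.
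\end{proof}

The last lemma says that the fluid remembers a jump $z$ for a time of order $\log|z|$. Write $\bar\eta(r):=\eta(\{|z|>r\})$ and $\mathsf T_R:=\inf\{n\ge1:w_n\in\mB_R\}$.

\begin{lemma}\label{return}
For $R\ge1$ there is $a\ge1$ such that, for all $x\in\mB_R$, $n\ge1$ and $r\ge1$ with $n\bar\eta(r)\le1$,
$$
\mP_x(\mathsf T_R>n)\ge\tfrac16\,\bar\eta(r\e^{an}).
$$
\end{lemma}

\begin{proof}
Consider the event that $L$ has exactly one jump larger than $r$ on $[0,n]$, that it occurs at a time $t_0\le1$, and that its size $z$ satisfies $|z|>r\e^{an}$. Its probability is $\bar\eta(r\e^{an})\e^{-n\bar\eta(r)}\ge\frac13\bar\eta(r\e^{an})$. We condition on this event and on $(t_0,z)$.

Let $L'$ be $L$ with the jumps larger than $r$ removed. Its law is not affected by the conditioning. It is the sum of a drift of size at most $Cr$ and a martingale of variance at most $Cr^2$ per unit time. Put $\|w\|_*^2:=\sum_k|k|^{-2}|w_k|^2$. The nonlinearity preserves both $\|\cdot\|$ and $\|\cdot\|_*$, so It\^o's formula gives
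\begin{align}
\|w_t\|^2&=\|Qz\|^2\1_{t\ge t_0}-2\nu\int_0^t\|\nabla w_s\|^2\dif s+X_t,\label{ens}\\
\|w_t\|_*^2&=\|Qz\|_*^2\1_{t\ge t_0}-2\nu\int_0^t\|w_s\|^2\dif s+X_t^*.\label{ene}
\end{align}
Here
$$
X_t:=\|x\|^2+2\<w_{t_0-},Qz\>\1_{t\ge t_0}+2\int_0^t\<w_{s-},Q\dif L'_s\>+[QL']_t,
$$
and $X^*$ is defined in the same way from the product associated with $\|\cdot\|_*$. By \eqref{ens}, stopping, and the inequalities of Burkholder--Davis--Gundy and Young,
$$
\mE\sup_{t<t_0}\|w_t\|^2\le Cr^2,\qquad\mE\sup_{t\le n}\|w_t\|^2\le C(|z|^2+n^2r^2)\le C|z|^2.
$$
The constants depend on $R$ but not on $a,n,r,t_0,z$. It follows that $\mE\sup_{t\le n}(|X_t|+|X_t^*|)\le Cnr|z|$. Hence, with conditional probability at least $1/2$,
\begin{equation}\label{rem}
\sup_{t\le n}(|X_t|+|X^*_t|)\le2Cnr|z|.
\end{equation}

Assume \eqref{rem}. Choose $\kappa$ so that $\|\cdot\|^2\le\kappa\|\cdot\|_*^2$ on the range of $Q$, and put $Z_t:=\|w_t\|^2-\kappa\|w_t\|_*^2$. We have
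$$
\|\nabla w_t\|^2-\kappa\|w_t\|^2-\kappa Z_t=\sum_k\big(|k|-\kappa/|k|\big)^2|(w_t)_k|^2\ge0.
$$
By \eqref{ens} and \eqref{ene}, the process
$$
Z_t+2\nu\kappa\int_0^tZ_s\,\dif s-(X_t-\kappa X_t^*)
$$
therefore starts at zero and is nonincreasing. Variation of constants gives $Z_t\le Cnr|z|$ on $[0,n]$. Insert $\|w_s\|^2=\kappa\|w_s\|_*^2+Z_s$ into \eqref{ene} and use variation of constants again. For $t\in[t_0,n]$ we get
$$
\|w_t\|^2\ge\|w_t\|_*^2\ge\e^{-2\nu\kappa n}\|Qz\|_*^2-Cnr|z|\ge r|z|\big(c\,\e^{(a-2\nu\kappa)n}-Cn\big).
$$
For large $a$, this exceeds $R^2$ for all $n\ge1$. Thus \eqref{rem} implies $\mathsf T_R>n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main}]
The continuity statement is Lemma \ref{SF}. By Lemma \ref{irr} and \eqref{small}, with $\varphi=P_1(0,\cdot)$, the kernel $P_1$ is irreducible and aperiodic, and all balls are small.

\smallskip
\emph{Sufficiency in} (i). Assume \eqref{log}, and let
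$$
D:=\Big\{x:\int_0^1P_s(x,\mB_{R_0})\,\dif s\ge\frac{\nu}{4C_0}\Big\}.
$$
Lemma \ref{lyap} gives $P_1V_0\le V_0-\nu/4+C_0\1_D$. For $x\in D$,
$$
P_n(x,A)\ge\frac{\nu}{4C_0}\inf_{y\in\mB_{R_0}}\inf_{t\in[n-1,n]}P_t(y,A),
$$
so $D$ is small by Lemma \ref{irr}. Theorem \ref{MT}(a) yields a unique $P_1$-invariant probability measure $\mu$, and convergence along the integers. Each $\mu P_t$ is also $P_1$-invariant and hence equals $\mu$. Finally, $\|P_t(x,\cdot)-\mu\|_{\rm Var}$ is nonincreasing in $t$.

\smallskip
\emph{Necessity in} (i). Suppose that \eqref{log} fails, that is, $\int_0^\infty\bar\eta(\e^s)\dif s=\infty$. For $k\ge0$ put $s_k:=\inf\{s\ge0:\bar\eta(\e^s)\le2^{-k}\}$. Then $\bar\eta(\e^{s_k})\le2^{-k}$ and $\sum_k2^{-k}(s_{k+1}-s_k)=\infty$. Fix $R\ge1$, take $a$ from Lemma \ref{return}, and set
$$
n_k:=\Big\lfloor\min\Big(2^k,\frac{s_{k+1}-s_k}{2a}\Big)\Big\rfloor.
$$
We still have $\sum_k2^{-k}n_k=\infty$. If $n_k\ge1$, then $s_k+an_k<s_{k+1}$, and Lemma \ref{return} with $r=\e^{s_k}$ gives
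$$
\mP_x(\mathsf T_R>n_k)\ge2^{-k-4},\qquad x\in\mB_R.
$$
This bound is trivial if $n_k=0$. The decreasing rearrangement of $\mathsf T_R$ is thus at least $n_k$ on $(2^{-k-5},2^{-k-4})$, so $\mE_x\mathsf T_R\ge\sum_k2^{-k-5}n_k=\infty$. By \eqref{Kac}, an invariant probability measure would vanish on every ball, which is impossible.

\smallskip
\emph{Proof of} (ii). By Lemma \ref{lyap}, $P_1V_p\le(1-c)V_p+C\1_{\mB_R}$ for some $c,R>0$. Theorem \ref{MT}(b) gives the estimate at integer times. It extends to all times because $P_sV_p\le CV_p$ for $s\le1$.

\smallskip
\emph{Proof of} (iii). By (i), \eqref{log} holds, and so $n\bar\eta(\e^n)\to0$. Choose $R\ge1$ with $\mu(\mB_R)>0$. By Theorem \ref{MT}(c), there are $x\in\mB_R$ and $\gamma'>0$ such that $\mP_x(\mathsf T_R>n)\le C\e^{-\gamma'n}$. Lemma \ref{return} with $r=\e^n$ then gives $\bar\eta(\e^{(a+1)n})\le6C\e^{-\gamma'n}$ for large $n$. Hence \eqref{pow} holds for $0<p<\gamma'/(a+1)$.
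\end{proof}

\section{Appendix}

With $j\wedge l:=j_1l_2-j_2l_1$, a direct computation gives
\begin{equation}\label{Bjl}
B(e_j,e_l)=-\frac{j\wedge l}{|j|^2}\,e_{j+l},\qquad B_je_l=(j\wedge l)\big(|l|^{-2}-|j|^{-2}\big)e_{j+l}.
\end{equation}

\begin{proof}[Proof of Lemma \ref{flow}]
Let $f$ and $g$ have Fourier coefficients $|j|^{-1}\e^{\rho|j|}|w_j|$ and $\e^{\rho|l|}|w'_l|$. Since $|j\wedge l|\le|j||j+l|$, we have $\e^{\rho|k|}|B(w,w')_k|\le|k|(fg)_k$. Part (i) follows from
$$
\|fg\|_{H^{-1/2}}\le C\|fg\|_{L^{4/3}}\le C\|f\|_{H^1}\|g\|_{L^2}.
$$
In particular, $\|\e^{\nu t\Delta/2}B(w,w')\|_\rho\le Ct^{-3/4}\|w\|_\rho\|w'\|_\rho$. The equation
$$
w_t=\e^{\nu t\Delta}x+Q\ell_t+\int_0^t\e^{\nu(t-s)\Delta}\big[\nu\Delta Q\ell_s+B(w_s,w_s)\big]\dif s
$$
is therefore solved by contraction in the norm $\sup_{t\le t_*}\|w_t\|_\rho$, where $t_*$ depends only on $\rho$ and on bounds for $\|x\|_\rho$ and $\|\ell\|_\infty$. The same argument applies to the linearized equation, with the weights $\rho$ and $0$. This proves (iv), and also local well-posedness in $H$.

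The function $v:=w-Q\ell$ satisfies
$$
\frac12\frac{\dif}{\dif t}\|v\|^2+\nu\|\nabla v\|^2=\<\nu\Delta Q\ell+B(w,Q\ell),v\>\le C|\ell|(1+|\ell|+\|v\|)\|v\|.
$$
This gives global existence, boundedness on bounded sets, and the decay for $\ell=0$. Smoothness follows from the implicit function theorem. The derivatives of $\Phi$ solve linear Volterra equations with kernel $O((t-s)^{-3/4})$, so the singular Gronwall lemma bounds them. This proves (ii).

Finally, $\|\e^{\nu t\Delta}f\|_{\rho+\nu t/2}\le\|\e^{\nu t\Delta/2}f\|_\rho$. So the contraction argument also works in the norm $\sup_{r\le t_*}\|w_r\|_{\nu r/2}$, for initial data bounded in $H$. Apply it on $[s-t_*,s]$ with $t_*\le t/2$, and use (ii) to bound the initial value. This gives (iii) with $\rho=\nu t_*/2$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lattice}]
Call a step $l\to l+j$, with $j\in\cZ$, \emph{admissible} if $j\wedge l\ne0$ and $|l|\ne|j|$. The numbers $j\wedge l$, $|j|^2$ and $|l|^2$ are integers. Hence, for an admissible step, the second coefficient in \eqref{Bjl} has modulus at least a constant $c>0$. We must reach $k$ from $\cZ$ in $O(|k|)$ admissible steps.

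Call a line $l+\R j$ \emph{free} if it misses the closed disc of radius $\max_{j'\in\cZ}|j'|$ about the origin. All steps $\pm j$ along a free line are admissible. By {\bf (H$_Q$)}, there are nonparallel $a,b\in\cZ$ with $|a|<|b|$ and $a\cdot b\ge0$. The steps $b\to b+a\to b+2a\to\cdots$ are admissible. For large $n$ the line $na+\R b$ is free, so all points $na+n'b$, $n'\in\Z$, can be reached.

Some of these points are arbitrarily far from all the lines $\R j$, $j\in\cZ$, and near them every step is admissible. Since $\cZ$ generates $\Z^2$, each of the finitely many cosets of $\Z a+\Z b$ contains a reachable point $l$ for which both $l+\R a$ and $l+\R b$ are free. Fix one such point in each coset. If $|k|$ is large, one of the lines $k+\R a$ and $k+\R b$ is free. Then $k$ is reached from the chosen point of its coset along two free lines, in $O(|k|)$ steps.

For each of the finitely many remaining $k$, choose $j\in\cZ$ not parallel to $k$. The line $k+\R j$ misses the origin, so it meets the circle of radius $|j|$ in at most two points, and their distance is less than $2|j|$. After replacing $j$ by $-j$ if necessary, no point $k-nj$ with $n\ge1$ lies on this circle. Thus $k$ is reached from $k-nj$ with $n$ large.
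\end{proof}

\end{document}
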